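\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\pa}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\lb}{\bar\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Blow up rates near the Simons cone]{Prescribed and quantized blow up rates for time-like minimal hypersurfaces asymptotic to the Simons cone}
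\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $O(n)\times O(n)$ invariant time-like hypersurfaces of $\R^{1,2n}$, $n\ge4$, with vanishing mean curvature, which collapse as $t\to0$ by concentrating a stationary profile. Bahouri, Marachli and Perelman obtained the rates $t^{1+\nu}$ for $n=4$ and irrational $\nu>1/2$. We prove, for all $n\geq4$, that a smooth positive function $\lam\to0$ is the exact neck size of such a solution if and only if $\lam'\to0$ and $\lam\lam''\to0$. In particular every $\nu>0$ occurs. We also determine the exponents $\nu>0$ attained by $C^\infty$ solutions: for $n=4$ they are exactly the multiples of $1/3$. Smooth solutions can moreover collapse faster than any given rate. The main idea is to take the radius as the evolution variable.
\end{abstract}

\maketitle
\tableofcontents

\noindent{\sl Keywords:} Time-like minimal hypersurfaces, Simons cone, type II blow up, quantized rates.

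\section{Introduction}

\subsection{Setting of the problem}
This article concerns the speed at which a time-like minimal hypersurface can collapse onto the Simons cone $\{(x,x')\in\R^n\times\R^n:|x|=|x'|\}$. We assume throughout that $n\ge4$, which is the range where the cone minimizes area \cite{BGG}. Let $u(t,x)>0$ depend only on $t$ and $\rho=|x|$. The hypersurfaces
$$\Gamma(t)=\{(x,u(t,x)\omega):x\in\R^n,\ \omega\in\mathbb S^{n-1}\}$$
sweep out a hypersurface of $\R^{1,2n}$ with zero mean curvature when
\begin{equation}\label{NW}
(1+u_\rho^2)u_{tt}-(1-u_t^2)u_{\rho\rho}-2u_tu_\rho u_{t\rho}+(n-1)(1+u_\rho^2-u_t^2)\Big(\frac1u-\frac{u_\rho}\rho\Big)=0.
\end{equation}
By a \emph{solution} we mean a positive radial $C^2$ function satisfying \eqref{NW} and $1+u_\rho^2-u_t^2>0$. The cone is $u=\rho$. There is a smooth stationary solution $Q$ with $Q(0)=1$ and
$$Q(\rho)-\rho\sim d\rho^{-\alpha}\quad(\rho\to\infty),\qquad d>0,\qquad \alpha=\tfrac12\big(2n-3-\sqrt{4n^2-20n+17}\big).$$
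We write $Q_a=aQ(\cdot/a)$ and $\beta=1+\alpha$. Thus $\beta=3$ if $n=4$, and $2<\beta<3$ if $n\ge5$.

The \emph{neck} of a solution is $\lam(t)=u(t,0)$. A solution on $(0,T]\times\R^n$ \emph{concentrates $Q$} if, as $t\to0$, we have $\lam(t)\to0$ and
\begin{equation}\label{conc}
\lam(t)^{-1}u\big(t+\lam(t)s,\lam(t)y\big)\longrightarrow Q(y)\quad\text{in }C^2_{\rm loc}(\R_s\times\R^n_y).
\end{equation}
The curvature of $\Gamma(t)$ then blows up, and $\lam(t)^{-1}\Gamma(t)$ tends to the minimal hypersurface defined by $Q$.

Bahouri, Marachli and Perelman \cite[Theorem 1.2]{BMP} constructed solutions concentrating at the rate $t^{1+\nu}$ for $n=4$ and irrational $\nu>1/2$. Their solutions have finite regularity, like those of Krieger, Schlag and Tataru \cite{KST} for critical semilinear equations. We know of no later extension of their result for \eqref{NW}. In the semilinear case, the range $\nu>0$ was reached in \cite{KS,GK}, and some rates other than powers in \cite{DHKS}.

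For smooth solutions one expects a discrete set of exponents. Such solutions were built by Vel\'azquez \cite{Vel} for the parabolic mean curvature flow, and in \cite{MRR,Col,GIN} for supercritical semilinear dispersive equations. Mizoguchi \cite{Miz} classified the rates for a supercritical heat equation. On the other hand, Kadar \cite{Kad} showed that quantization fails for nonradial multi-solitons of the critical wave equation.

Our purpose is to find all the possible necks for \eqref{NW}, and then the exponents which are compatible with smoothness.

\subsection{Statement of the results}
Higher regularity will be expressed through the following condition, where $0<\theta\le1$:
\begin{equation}\label{H}\tag{$H_\theta$}
|\lam^{(k)}|\le A_k\lam^{1-\theta k}\quad\text{for all }k\ge1.
\end{equation}

\begin{theorem}\label{T1}
Let $n\ge4$, and let $\lam$ be smooth and positive for small $t>0$, with $\lam(t)\to0$ as $t\to0$. Then $\lam$ is, on some interval $(0,T]$, the neck of a solution $u$ concentrating $Q$ if and only if
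\begin{equation}\label{adm}
\lam'(t)\to0\quad\text{and}\quad\lam(t)\lam''(t)\to0\qquad\text{as }t\to0.
\end{equation}
In that case, for every small $\delta>0$, one can choose $T$ and $u$ so that:
\begin{enumerate}
\item $u=\rho$ for $\rho\ge\delta$;
\item $u$ is $C^\infty$ on $[0,T]\times\R^n$ outside a characteristic cone $t=\gamma_+(\rho)$, where $\gamma_+(\rho)\sim\sqrt2\rho$;
\item for every $\theta$ such that \eqref{H} holds and every integer $L<1+\beta/\theta$, the function $u$ is of class $W^{L,\infty}_{\rm loc}$ on $([0,T]\times\R^n)\setminus\{0\}$.
\end{enumerate}
\end{theorem}

For power rates we recover all the conclusions of \cite[Theorem 1.2]{BMP}, with no restriction on $\nu$. As in that paper, $X_L$ is the set of pairs $(u_0,u_1)$ with $\nabla(u_0-Q),u_1\in H^{L-1}(\R^4)$, $\inf u_0>0$ and $\inf(1+|\nabla u_0|^2-u_1^2)>0$.

\begin{theorem}\label{T2}
Let $\nu>0$ be any real number, $\lam=t^{1+\nu}$, and $L$ the largest integer less than $1+\beta(1+\nu)$. Near the origin, the solution of Theorem \ref{T1} satisfies
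\begin{equation}\label{point}
|\pa_{t,\rho}^j(u-\rho)|\le C(t+\rho)^{\beta(1+\nu)}\rho^{-\alpha-j}\qquad(\rho\ge t^{1+\nu},\ j\le L).
\end{equation}
Assume that $n=4$, so that $L=\lceil3\nu\rceil+3$. Then $(u,u_t)\in C((0,T],X_L)$, and
$$u=Q_\lam+\fg_0+\eta=\lam\big(Q+\zeta(t,\cdot)\big)(x/\lam),\qquad u_t=\fg_1+\eta_1=\zeta_1(t,x/\lam),$$
where, as $t\to0$,
$$\|\nabla\eta\|_{H^2}+\|\eta_1\|_{H^2}\to0,\qquad\|\nabla\zeta\|_{\dot H^s}+\|\zeta_1\|_{\dot H^s}\to0\quad(2<s\le L-1).$$
The radial functions $\fg_0,\fg_1$ are independent of $t$, compactly supported and smooth away from $0$. They satisfy $\|\nabla\fg_0\|_{H^s}+\|\fg_1\|_{H^s}\le C_s\delta^{3\nu+2-s}$ for $0\le s<3\nu+2$, and
$$\fg_0\sim\frac d{3\nu+4}(\sqrt2\rho)^{3\nu+1},\qquad\fg_1\sim d(\sqrt2\rho)^{3\nu}\qquad(\rho\to0).$$
\end{theorem}

The third result deals with solutions which are $C^\infty$ on the whole of $(0,T]\times\R^n$.

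\begin{theorem}\label{T3}
Let $n\ge4$.
\begin{enumerate}
\item For every integer $\ell>\beta$, there is a $C^\infty$ solution which concentrates $Q$, equals $\rho$ for large $\rho$, and has neck $\lam(t)\sim t^{\ell/\beta}$.
\item Let $\lam$ be the neck of any $C^\infty$ solution concentrating $Q$. If $n\ge5$, assume also that $\lam(s)\le C\lam(t)$ for $s\le t$. Then $\log\lam(t)/\log t$ has a limit as $t\to0$, and this limit belongs to $\beta^{-1}\N\cup\{\infty\}$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor}
Let $\nu>0$. A $C^\infty$ solution concentrating $Q$ with neck comparable to $t^{1+\nu}$ exists if and only if $\beta(1+\nu)\in\N$. For $n=4$ this means $3\nu\in\N$. Moreover, given any positive nondecreasing function $\phi$ on $(0,1]$, some $C^\infty$ solution concentrates $Q$ with $\lam\le\phi$ near $0$.
\end{cor}

\begin{remark}\quad
\begin{itemize}
\item Theorem \ref{T1} allows $t/|\log t|$, $t^{3+\sin\log|\log t|}$ and $\exp(-1/t)$. The last function satisfies \eqref{H} for all $\theta$, so it gives a $C^\infty$ solution.
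\item The index $L$ of Theorem \ref{T2} is at least the index $2\lfloor\frac32\nu+\frac54\rfloor+1$ of \cite{BMP}.
\item Since $\lam=o(t)$, the limit in Theorem \ref{T3} is at least $1$. Every allowed value is thus attained, except possibly the value $1$ when $n=4$. We leave that case open, as well as the need for the extra assumption when $n\ge5$.
\end{itemize}
\end{remark}

\subsection{Strategy of the proof}
Equation \eqref{NW} has two independent variables, so it is also hyperbolic with $\rho$ as the evolution variable. We solve it outward from the data $u(t,0)=\lam(t)$, $u_\rho(t,0)=0$. This exchange of variables is classical in control theory, see \cite{Cir}. It is effective here because the cone is an attractor for increasing $\rho$. The construction of a singularity thereby becomes a small data global existence problem.

Section \ref{S2} describes $Q$ and the characteristics. Section \ref{S3} treats the inner region $\rho\le R\lam(t)$, and Section \ref{S4} the outer region $\rho\ge R\lam(t)$. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S5}.

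For the first part of Theorem \ref{T3} the neck must be tuned. This is done in Section \ref{S6} by alternating inner and self-similar corrections, as in \cite{KST,BMP}. We use symbol classes rather than expansions, in the spirit of \cite{Kad}. In Section \ref{S7} we transport regularity along the light cone toward its vertex (see \cite{KK} for a related use of transport equations), and conclude by a Liouville theorem. Two linear lemmas are proved in the appendix.

We write $p=n-1$ and $q=p-\beta\ge0$, so that $q(q+1)=p(p-3)$. We also set
$$\pa=(\pa_t,\pa_\rho),\qquad[z]=|z|/\rho+|\pa z|,\qquad v=u-\rho,\qquad e=[v]+\rho|\pa^2v|.$$
Radial functions are identified with even functions of $\rho$. The letter $\chi$ denotes a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\section{The stationary solution and the characteristics}\label{S2}

\subsection{Asymptotic behavior of the stationary solution}
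It is known \cite{BGG,Vel} (see also \cite[Section 2]{GS}) that $Q$ is smooth and even, that $Q>\rho$ and $Q''>0$, and that $Q-\rho\sim d\rho^{-\alpha}$ with $d>0$. The function $Q/\rho$ solves an autonomous equation in $\log\rho$, whose linearization at $1$ has exponents $-\beta$ and $-\beta-2q-1$. Hence
\begin{equation}\label{Q}
Q=\rho+d\rho^{-\alpha}+O(\rho^{-\alpha-1}),\qquad\Lambda Q:=Q-\rho Q'=\beta d\rho^{-\alpha}+O(\rho^{-\alpha-1}),
\end{equation}
and these expansions may be differentiated. By convexity, $0\le Q'<1$ and $\Lambda Q>0$.

\subsection{The equation as an evolution in the radius}
When $|u_t|<1$, equation \eqref{NW} reads
$$\cN(u):=\Box_uu+p\Big(1+\frac{u_\rho^2}{1-u_t^2}\Big)\Big(\frac{u_\rho}\rho-\frac1u\Big)=0,$$
where
$$\Box_u=\pa_\rho^2+(c_++c_-)\pa_t\pa_\rho+c_+c_-\pa_t^2,\qquad c_\pm=\frac{u_tu_\rho\pm(1+u_\rho^2-u_t^2)^{1/2}}{1-u_t^2}.$$
The characteristic fields $\pa_\pm=\pa_\rho+c_\pm\pa_t$ satisfy
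\begin{equation}\label{fact}
\pa_\mp\pa_\pm z=\Box_uz+(\pa_\mp c_\pm)z_t.
\end{equation}
We call $u$ \emph{tame} if
\begin{equation}\label{tame}
u/\rho\ge\tfrac12,\qquad|u_\rho|\le\tfrac54,\qquad|u_t|\le\tfrac1{10},\qquad\rho|\pa^2u|\le1+\sup\rho Q''.
\end{equation}
Then $1\le\pm c_\pm\le2$, and $\pa_\rho$ is a convex combination of $\pa_+$ and $\pa_-$. A \emph{triangle} is a set $\{|t-t_0|+2\rho\le\sigma\}$, possibly truncated by an upper bound on $\rho$. It contains the two characteristics and the segment $t=\rm const$ which join any of its points to the axis.

Away from the axis we use the classical theory of strictly hyperbolic equations in two variables \cite[Chapter IV]{Hor}. Smooth noncharacteristic data have a local smooth solution, unique in its domain of determinacy. It continues as long as it stays bounded in $C^2$ and $(u,\pa u)$ stays in a compact part of the region of hyperbolicity. Data which are $C^2$-close to those of the cone give a solution $C^2$-close to the cone on a given compact part of its domain of determinacy.

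The next lemma expresses the well-known linear degeneracy of the minimal surface equation. Put
$$D_\pm=\rho\pa_\pm,\qquad\ba=(a_0,a_+,a_-)=(v/\rho,\pa_+v,\pa_-v),\qquad K_k=D_-^ka_-.$$

\begin{lemma}\label{hier}
For a smooth tame solution in $\rho>0$ and $k\ge1$, one has
\begin{equation}\label{Kk}
D_+K_k=\Xi_k(\ba)K_k+F_k,\qquad\Xi_k(0)=k-p.
\end{equation}
Here $F_k$ is a finite sum of terms $G(\ba)K_{j_1}\cdots K_{j_i}$ with $1\le j_l<k$ and $\sum j_l\le k$. The functions $\Xi_k$ and $G$ are smooth, and $G(0)=0$ when $i=0$. The same holds with the signs exchanged. Every derivative of $u$ of order $k+1$ is a smooth function of $\rho$, $\ba$ and $(D_\pm^ja_\pm)_{j\le k}$.
\end{lemma}

\begin{proof}
The characteristic equation is $c_\pm^2=1+(1+a_\pm)^2$. Thus $c_\pm$ and $\pa u$ are smooth functions of $\ba$. By \eqref{fact}, $\big(1-(1+a_\pm)u_t/c_\pm\big)\pa_\mp a_\pm=\Box_uu$. Therefore
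\begin{equation}\label{Riem}
D_\pm a_0=a_\pm-a_0,\qquad D_\mp a_\pm=S_\pm(\ba)=-p(a_++a_-+2a_0)+O(|\ba|^2),
\end{equation}
with $S_\pm$ smooth. Since $c_\pm$ depends on $a_\pm$ only, it follows that
$$[D_+,D_-]=\Xi(\ba)(D_--D_+),\qquad\Xi(0)=1.$$
Hence $D_+K_{k+1}=D_-D_+K_k+\Xi\,(K_{k+1}-D_+K_k)$. We have $D_+K_0=S_-$ and $D_-\ba=(a_--a_0,S_+,K_1)$, so \eqref{Kk} follows by induction. For the last statement, reorder any mixed derivative of $a_\pm$ so that $D_\mp$ acts first, and lower its order by \eqref{Riem}.
\end{proof}

\section{The solution in the inner region}\label{S3}

\subsection{The Cauchy problem on the axis}
A function is \emph{flat} if each of its derivatives is $O(\rho^N)$ for all $N$, uniformly in $t$. The following argument is of Fuchsian type, compare \cite{KL}.

\begin{lemma}\label{flat}
Let $U$ be smooth on the part $\rho>0$ of a triangle. Assume that $U$ satisfies \eqref{tame} with a uniform margin, and that $|\pa^jU|\le C_j\rho^{1-j}$ for $j\ge1$. If $f$ is flat, then for small $\rho$ there is a flat $z$ with $\cN(U+z)=\cN(U)-f$.
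\end{lemma}

\begin{proof}
Solve the equation with zero data for $z$ on $\rho=\ep$, and put $u=U+z$. While $u$ is tame,
$$\Box_uz+\rho^{-1}B\cdot(z/\rho,\pa z)=-f,$$
where $B$ is a smooth function of $(\rho/u,\rho/U,\pa u,\pa U,\rho\pa^2U)$. Let $E_k(\rho)=\sum_{j\le k}\sup_t\rho^j[\pa_t^jz]$. Differentiate in $t$, use \eqref{fact}, and integrate along the characteristics and the lines $t=\rm const$. For $k\ge1$ and all $N$, this gives
$$E_k(\rho)\le C_k\int_\ep^\rho E_k(s)\frac{ds}s+C_{k,N}\rho^N,$$
provided $E_{\max(1,k-1)}$ is bounded. Gronwall's lemma yields $E_k=O(\rho^N)$ for $N>C_k$, uniformly in $\ep$.

With $k=1$, and the equation to bound $z_{\rho\rho}$, we see that $u$ exists and stays tame up to a radius independent of $\ep$. Induction on $k$ then bounds all $t$ derivatives, and the equation bounds the others. We let $\ep\to0$ by Ascoli's theorem.
\end{proof}

A series $\sum u_j(t)\rho^{2j}$ with $u_0=\lam$ solves $\cN(u)=0$ formally if and only if
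\begin{equation}\label{rec}
(2j+2)(2j+1+p)u_{j+1}=P_j\qquad(j\ge0),
\end{equation}
where $P_j$ is a polynomial in $\lam^{-1}$, $(1-\lam'^2)^{-1}$ and $(u_i,u_i',u_i'')_{i\le j}$. Let $\lam$ be smooth and positive on a compact interval, with $|\lam'|<1/10$. Borel's lemma gives a smooth even $U$ with this Taylor series. Lemma \ref{flat} with $f=\cN(U)$ then gives a smooth solution near the axis with neck $\lam$.

The next estimate loses no derivative on the axis.

\begin{lemma}\label{axis}
Let $u$ be radial, $C^2$ and tame, with $|\pa^2u|\le A$, on a compact set $\cK$. Assume that $\cK$ contains the characteristics and the segment $t=\rm const$ joining each of its points to the axis. Let $z$ be radial and $C^2$, with
$$|\Box_uz+pz_\rho/\rho|\le A(|z|+|\pa z|)+F$$
for a constant $F$. Then
$$\sup_\cK(|z|+|\pa z|)\le C\Big(\sup_{\cK\cap\{\rho=0\}}(|z|+|z_t|)+F\Big),\qquad C=C(A,\max\nolimits_\cK\rho).$$
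\end{lemma}

\begin{proof}
Since $c_++c_-=O(\rho)$, we have $2z_\rho=\pa_+z+\pa_-z+O(\rho|z_t|)$. Thus
$$\pa_\mp(\rho^{p/2}\pa_\pm z)=\rho^{p/2}\Big(-\frac p{2\rho}\pa_\mp z+O(|z|+|\pa z|+F)\Big).$$
Let $X(\rho)$ be the maximum of $|z|$ and $|\pa_\pm z|$ on the slice of $\cK$ at radius $\rho$. Integrating this identity, and $\pa_\rho(\rho^{p/2}z)$, from the axis gives
$$X(\rho)\le Y(\rho):=\rho^{-p/2}\int_0^\rho s^{p/2}\Big(\frac p{2s}X+CX+CF\Big)ds.$$
Now $Y'=\frac p{2\rho}(X-Y)+CX+CF\le CY+CF$, and $\limsup_{\rho\to0}Y\le X(0)$.
\end{proof}

This implies \emph{uniqueness}: if $u$ is a solution as in the lemma, any solution $\tilde u$ with the same neck equals $u$ on $\cK$. Indeed $\tilde u_\rho/\rho$ is bounded. Subtracting the two equations \eqref{NW} therefore shows that $z=u-\tilde u$ satisfies the hypothesis with $F=0$.

\subsection{Estimate of the solution in the inner region}

\begin{proposition}\label{inner}
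Let $R\ge1$. Let $\lam$ be smooth on $[-3R,3R]$ with $\lam(0)=1$, and put $\ep=\sup(|\lam'|+|\lam''|)$. If $\ep$ is small in terms of $R$, there is a smooth tame solution with neck $\lam$ on $\{|t|+2\rho\le3R,\ \rho\le R\}$, and
$$\|u-Q\|_{C^2}\le C_R\ep.$$
If also $|\lam^{(k)}|\le A_k\omega^k$ for all $k\ge1$, with $\omega\le1$, then $|\pa_t^k\pa_\rho^ju|\le C\omega^k$ for all $j,k\ge0$, where $C$ depends only on $R$, $j$, $k$ and $(A_i)$.
\end{proposition}

\begin{proof}
Write the equation as
$$\Box_uu+p\frac{u_\rho}\rho=G:=\frac pu\Big(1+\frac{u_\rho^2}{1-u_t^2}\Big)-\frac{pu_\rho^3}{\rho(1-u_t^2)}.$$
We shall use that, for even $z$,
\begin{equation}\label{ode}
z_{\rho\rho}+p\frac{z_\rho}\rho=g\quad\Longrightarrow\quad\frac{z_\rho}\rho=\int_0^1s^pg(t,s\rho)\,ds.
\end{equation}
Assume $\|u-Q\|_{C^2}\le1/(10R)$ up to some radius. This holds near the axis by \eqref{rec}, and it implies that $u$ is tame and $|u_\rho|\le C\rho$. Both $u-Q$ and $u_t$ then satisfy the hypothesis of Lemma \ref{axis} with $F=0$, so they are $O(\ep)$ in $C^1$. By \eqref{ode}, $(u-Q)_{\rho\rho}=O(\ep)$ as well. A continuity argument proves the first assertion.

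We next show by induction on $k$ that
$$|\pa_t^ku|+|\pa\pa_t^ku|\le C\omega^k,\qquad|\pa_t^{k-1}u_\rho|\le C\rho\,\omega^{k-1}.$$
The case $k=1$ follows from the argument above. For $k\ge2$, differentiate the equation $k$ times in $t$. In the terms coming from $u_\rho^3/\rho$, attach $1/\rho$ to the factor with the fewest $t$ derivatives, which has at most $k-2$ of them. Then $\pa_t^ku$ satisfies the hypothesis of Lemma \ref{axis} with $F=C\omega^k$. This gives the first bound, and \eqref{ode} gives the second.

Finally, put $\xi=u_\rho/\rho$ and $g=G-(c_++c_-)u_{t\rho}-c_+c_-u_{tt}$. By \eqref{ode}, bounds on $\pa_t^k\pa_\rho^jg$ give the same bounds on $\pa_t^k\pa_\rho^j\xi$ and $\pa_t^k\pa_\rho^{j+2}u$. We have $\pa_\rho(u_\rho^3/\rho)=3\xi u_\rho u_{\rho\rho}-\xi^2u_\rho$. So for $j\ge1$, $\pa_\rho^jg$ involves at most $j+1$ radial derivatives of $u$ and $j-1$ of $\xi$. Induction on $j$ ends the proof.
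\end{proof}

\section{The solution in the outer region}\label{S4}

\subsection{Linear estimates}
Put $\cP_uz=\Box_uz+2p(z_\rho/\rho+z/\rho^2)$. For $u=\rho$, this is the linearization of $\cN$ at the cone. Let $\Delta$ be a triangle and $\rho_*$ a positive continuous function, and set
$$\Omega=\Delta\cap\{\rho\ge\rho_*(t)\},\qquad\Sigma=\Delta\cap\{\rho=\rho_*(t)\}.$$

\begin{lemma}\label{lin}
Let $u$ be tame on $\Omega$, let $z\in C^2(\Omega)$, and put $g=|\cP_uz|+e[z]/\rho$. For $0\le b\le b_0<\beta$,
\begin{equation}\label{lin1}
\sup_\Omega\rho^b[z]\le C_{b_0}\Big(\sup_\Sigma\rho^b[z]+\sup_\Omega\rho^{b+1}g\Big).
\end{equation}
If $\rho_*$ is constant, then
\begin{equation}\label{lin2}
\sup_\Omega\rho^\beta[z]\le C\Big(\sup_\Sigma\rho^\beta[z]+\int_{\rho\ge\rho_*}\rho^\beta\sup_tg\;d\rho\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=\rho^pz$. Then $\rho^p[z]$ is comparable to $|Z|/\rho+|\pa_+Z|+|\pa_-Z|$. By \eqref{fact},
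$$\pa_\mp\pa_\pm Z=q(q+1)Z/\rho^2+O(\rho^pg),\qquad|Z_\rho|\le\max_\pm|\pa_\pm Z|.$$
Each point of $\Omega$ is joined to $\Sigma$, within $\Omega$, by integral curves of $\pa_\pm$ and $\pa_\rho$. Let $X=\max_\pm\sup_\Omega\rho^{b-p}|\pa_\pm Z|$ and $Y=\sup_\Omega\rho^{b-p-1}|Z|$, and let $M$ be the bracket in \eqref{lin1}. Integration along these curves gives
$$X\le CM+\frac{q(q+1)}{p-b}Y,\qquad Y\le CM+\frac X{p-b+1}.$$
Since $p-b>q$, this proves \eqref{lin1}.

If $\rho_*$ is constant, the same integration shows that $|\pa_\pm Z|$ and $|Z|$ are bounded by the solution $(X(\rho),Y(\rho))$ of
$$X'=q(q+1)Y/\rho^2+C\rho^p\sup_tg,\qquad Y'=X,$$
whose data at $\rho_*$ are their maxima on $\Sigma$. We have $\big(\rho^{-q}(X+qY/\rho)\big)'=C\rho^\beta\sup_tg$. This bounds $\rho^{-q}X$, hence $\rho^{-q-1}Y$, and proves \eqref{lin2}.
\end{proof}

\subsection{Solutions with a positive neck}

\begin{proposition}\label{outer}
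Let $0<\theta\le1$ and let $m\ge1$ be an integer with $\theta m<\beta$. There are $R\ge1$ and $\ep>0$ with the following property. Every smooth $\lam:\R\to(0,1]$ with $|\lam'|+|\lam\lam''|\le\ep$ is the neck of a smooth tame solution on $\R\times\R^n$. With $\lb=\max_{|t'-t|\le2\rho}\lam(t')$, one has for $\rho\ge R\lam(t)$
\begin{equation}\label{out1}
[v]\le C(\lb/\rho)^\beta,\qquad e\le C(\lb/\rho)^{\beta-1}.
\end{equation}
If \eqref{H} holds, then for $R\lam(t)\le\rho\le1$ and $k\le m$,
\begin{equation}\label{out2}
[\pa_t^kv]\le C\lb^{\beta-\theta k}\rho^{-\beta}.
\end{equation}
The constants are independent of $\lam$, except that the last one depends on $(A_k)$.
\end{proposition}

\begin{proof}
Put $v_k=\pa_t^kv$ and $\rho_*=R\lam$. The equation has the form $\cP_uv=\rho^{-1}\mathcal Q(v/\rho,\pa v)$, where $\mathcal Q$ is smooth and vanishes to second order at $0$. Hence, where $e$ is small, we have $e\le C([v]+\rho[v_1])$ and
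\begin{equation}\label{comm}
|\cP_uv_k|\le C_k\big(e[v_k]/\rho+\Pi_k/\rho+\Pi_k'\big).
\end{equation}
Here $\Pi_k$ and $\Pi_k'$ are the sums of the products $[v_{k_1}]\cdots[v_{k_i}]$ with $1\le k_l<k$ and with $\sum k_l$ equal to $k$ and to $k+1$ respectively. They vanish for $k\le1$.

Fix $b_0\in[\theta m,\beta)$ with $2b_0-1>\beta$. Then fix $\ep_0$ so small that, if $e\le\ep_0$ on $\Omega$, the terms $e[v_k]/\rho$ can be absorbed in \eqref{lin1} for all $k\le m$.

\emph{Existence.} We apply Proposition \ref{inner} after translating by $t$ and rescaling by $\lam(t)$. By uniqueness, it describes the solution on $\{\rho\le R\lam(t)\}$. In particular $\sup_\Sigma e\le CR^{-\beta}+C_R\ep$. Suppose that the solution exists on a triangle up to some radius, with $e\le\ep_0$ on $\Omega$. Estimate \eqref{lin1}, for $(z,b)=(v,0)$ and $(v_1,1)$, gives $\sup_\Omega e\le C\sup_\Sigma e$. This is at most $\ep_0/2$ if $R$ is large and then $\ep$ is small. The solution therefore continues to the whole triangle. By uniqueness, the solutions on different triangles fit together.

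\emph{Weights below $\beta$.} Let $\Delta$ have its apex at the point where the estimate is wanted, and let $\lb$ now denote the maximum of $\lam$ on its base. Under \eqref{H}, Proposition \ref{inner} with $\omega=\lam(t)^{1-\theta}$ gives $[v_k]\le C\lam^{-\theta k}$ on $\Sigma$. We claim that on $\Omega$
\begin{equation}\label{sub}
[v_k]\le C\rho^{-\theta k}(\lb/\rho)^{b-\theta k}\qquad(k\le m,\ \theta k\le b\le b_0).
\end{equation}
Assume this for indices less than $k$. In each product of \eqref{comm}, use the exponent $b-\theta(k-k_1)$ for the first factor and $\theta k_l$ for the others. As $\rho\le1$, we get
$$\Pi_k/\rho+\Pi_k'\le C\rho^{-1-\theta k}(\lb/\rho)^{b-\theta k},$$
and \eqref{lin1} gives \eqref{sub}. For $k\le1$ and $\theta=1$, neither \eqref{H} nor $\rho\le1$ is needed.

\emph{The weight $\beta$.} For $\rho\le R\lb$, \eqref{out2} follows from \eqref{sub}. For $\rho\ge R\lb$, estimate \eqref{sub} with $b=b_0$ gives $e\le C(\lb/\rho)^{b_0-1}$. Every product has at least two factors, so the right side of \eqref{comm} is at most $C\lb^{-\theta k}\rho^{-1}(\lb/\rho)^{2b_0-1}$. Estimate \eqref{lin2} with $\rho_*=R\lb$ now gives \eqref{out2}. The case $\theta=1$, $k\le1$ gives \eqref{out1}.
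\end{proof}

\section{Proof of the blow up results with prescribed neck}\label{S5}

Condition \eqref{adm} is necessary, as one sees by evaluating the $s$ derivatives of \eqref{conc} at $s=y=0$. We assume it from now on.

\subsection{Passage to a vanishing neck}\label{limit}
Extend $\lam$ by $0$ for $t\le0$. For $t\ge T_1$, replace it by
$$\lam(T_1)+\chi\big((t-T_1)/\lam(T_1)\big)\big(\lam(t)-\lam(T_1)\big).$$
If $T_1$ is small, $|\lam'|+|\lam\lam''|$ is as small as we wish on $(0,\infty)$. Let $\Theta$ be smooth and nondecreasing, with $\Theta=1$ on $[0,1/2]$ and $\Theta(s)=s$ for $s\ge2$. The functions $\lam_j=j^{-1}\Theta(j\lam)$ are smooth and positive, and tend uniformly to $\lam$. They satisfy $|\lam_j'|+|\lam_j\lam_j''|\le C(|\lam'|+|\lam\lam''|)$, and they inherit \eqref{H} uniformly in $j$.

Let $u_j$ be the solutions given by Proposition \ref{outer} with $\theta=m=1$. They are tame, so a subsequence converges in $C^1_{\rm loc}(\{\rho>0\})$ to a function $u$. By uniqueness, $u_j=Q_{1/j}$ on $\{t<-2\rho\}$, and the sequence is eventually constant on compact subsets of $\{t>2\rho\ge0\}$. Thus $u$ has neck $\lam$. Proposition \ref{inner}, applied for arbitrary $R$ and small $t$, gives \eqref{conc}.

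By \eqref{out1}, $e$ is small on $\{|t|\le3\rho\}$ and tends to $0$ at the origin in this sector. The point where a $\pa_\pm$ characteristic reaches the axis depends continuously on its position at $\rho=1$. So one of them, $t=\gamma_\pm(\rho)$, issues from the origin, and $\gamma_\pm\sim\pm\sqrt2\rho$. It is unique, because the difference $\psi$ of two such curves satisfies $\psi=O(\rho)$ and $|\psi'|\le|\psi|/(2\rho)$.

\emph{Smoothness off $\gamma_\pm$.} Let $P\notin\gamma_+$. Followed toward the axis, the $\pa_+$ characteristic through $P$ enters $\{|t|>2\rho>0\}$, where $(u_j)$ is locally bounded in $C^\infty$. The same is true for the characteristics of $u_j$ through nearby points. Integrating the linear equations \eqref{Kk} successively, we bound every $K_k$ near $P$, uniformly in $j$. Likewise all the $D_+^ka_+$ are bounded near points outside $\gamma_-$. By Lemma \ref{hier}, $u$ is smooth off $\gamma_+\cup\gamma_-$.

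\emph{$C^2$ regularity.} Let $P\in\gamma_+$; the case of $\gamma_-$ is symmetric. The functions $D_+a_+$ associated with $u_j$ are uniformly Lipschitz near $P$, by the previous step and Lemma \ref{hier}. In the sector $\{|t|\le3\rho\}$, $K_1$ is bounded and $\Xi_1\le-1$. Integrate \eqref{Kk} with $k=1$ from a small radius $\rho_1$. In a neighborhood of $P$ depending on $\rho_1$, this writes $K_1$ as $O(\rho_1)$ plus an integral involving only $\ba$, which is uniformly Lipschitz. Hence $(\pa^2u_j)$ is equicontinuous at $P$. So $u$ is a $C^2$ solution in $\{\rho>0\}$, and it satisfies \eqref{out1}.

\emph{Higher regularity.} Assume \eqref{H} and $\theta m<\beta$. Decreasing $T_1$ does not change $u_j$ near the origin, by uniqueness. Hence \eqref{out2} holds near the origin for $u_j$, and therefore for $u$. With the equation, it bounds $u_j$ in $C^{m+1}$ near the points of $\gamma_+$ close to the origin. Equation \eqref{Kk} propagates this bound along $\gamma_+$. Thus $u\in W^{m+1,\infty}_{\rm loc}$ near $\gamma_+\setminus\{0\}$.

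\subsection{The remote region}

\begin{lemma}\label{remote}
Let $\kappa\in\{0,1/2\}$. Let $u$ be a smooth solution near the segment $\{t=\kappa\rho,\ 0<\rho\le\rho_0\}$, along which $e\to0$ as $\rho\to0$. There is $c>0$ such that, for small $\delta$, the Cauchy data of $\rho+\chi(\rho/(c\delta))v$ on the ray $t=\kappa\rho$ have a smooth solution on $\{|t|\le\rho,\ \rho>0\}$. This solution is tame and equals $\rho$ for $\rho\ge\delta$.
\end{lemma}

\begin{proof}
Near the cone the characteristics have slopes close to $\pm\sqrt2$. So a point of the sector at radius $\rho$ depends only on the part of the ray with radii in $[\rho/C,C\rho]$. After rescaling by a dyadic radius, we have a Cauchy problem on a fixed compact set. Its data tend to those of the cone in $C^2$ as $\delta\to0$, uniformly in the dyadic radius. These problems have smooth solutions, which fit together by uniqueness. The support property holds with $c=1/(2C)$.
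\end{proof}

Apply the lemma with $\kappa=0$. The new solution equals $u$ on the sector for $\rho\le c'\delta$, by uniqueness. For $T<c'\delta$, we keep $u$ where $\rho\le t\le T$ and take the new solution where $\rho\ge t$. This proves Theorem \ref{T1}.

\subsection{The profile in the self-similar region}
The operator $\cP_\rho$ associated with the cone satisfies
$$\cP_\rho(\rho^{-\alpha}w)=\rho^{-\alpha}\cW w,\qquad\cW=\pa_\rho^2+\frac{2q+2}\rho\pa_\rho-2\pa_t^2.$$
For $h\in C^2(\R)$, a solution of the Euler--Poisson--Darboux equation $\cW w=0$ is given by Poisson's formula
$$\cE h(t,\rho)=c_q\int_{-1}^1h(t+\sqrt2\rho s)(1-s^2)^q\,ds,\qquad\cE1=1.$$
Take $h=\lam^\beta$, which is $C^2$ by \eqref{adm}, and let $u$ be the solution of Section \ref{limit}.

\begin{lemma}\label{prof}
Let $c>0$ and $\lb=\max_{[0,\sigma]}\lam$. As $\sigma\to0$,
$$\sup\big\{\rho^\beta[v-d\rho^{-\alpha}\cE h]:|t|+2\rho\le\sigma,\ \rho\ge c\sigma\big\}=o(\lb^\beta).$$
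\end{lemma}

\begin{proof}
Let $z=v-d\rho^{-\alpha}\cE h$ and $A\ge R$. We apply \eqref{lin2} to the operator $\cP_\rho$, with $\rho_*=A\lb=o(\sigma)$. By \eqref{out1},
$$|\cP_\rho z|=|\cP_\rho v|\le Ce[v]/\rho\le C\rho^{-1}(\lb/\rho)^{2\beta-1}.$$
So the integral in \eqref{lin2} is at most $CA^{1-\beta}\lb^\beta$.

Consider a point $(t,A\lb)$ of $\Sigma$ and freeze $a=\lam(t)$, with $Q_0=\rho$. Then $[u-Q_a]=o(1)$ at this point, uniformly in $t$. This follows from \eqref{conc} if $a/\lb$ is bounded below, and from \eqref{out1} if $a/\lb\to0$. Since $h'=o(\lb^{\beta-1})$ on $[-\sigma,\sigma]$, we also have $[\rho^{-\alpha}(\cE h-a^\beta)]=o(1)$. By \eqref{Q}, $[z]\le CA^{-\beta-1}+o(1)$ on $\Sigma$.

The supremum in the statement is therefore at most $(C/A+o(1))\lb^\beta$, and $A$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Condition \eqref{H} holds with $\theta=1/(1+\nu)$, and $\lb=(t+2\rho)^{1+\nu}$ in \eqref{out2}. Together with Proposition \ref{inner}, this gives $[\pa_t^kv]\le C\rho^{-k}(\lb/\rho)^\beta$ for $\rho\ge\lam(t)$ and $k\le L-1$. In this region $\lb/\rho$ is bounded. The equation then yields \eqref{point}, by induction on the number of $\rho$ derivatives.

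Let $n=4$. Continuity with values in $X_L$ follows from Theorem \ref{T1} and dominated convergence. Set $(\fg_0,\fg_1)=\chi(\rho/(c\delta))(v,v_t)|_{t=0}$, with $v$ as in Section \ref{limit}. By \eqref{point}, the dyadic piece of $(\fg_0,\fg_1)$ at radius $r\le\delta$ has norm $O(r^{3\nu+2-s})$ in $\dot H^{s+1}\times\dot H^s$, for $0\le s\le L-1$. Summation gives the bounds on $\fg_0$ and $\fg_1$. Their asymptotics follow from Lemma \ref{prof}, because $q=0$ and
\begin{equation}\label{dal}
\rho\,\cE h=\frac1{2\sqrt2}\int_{t-\sqrt2\rho}^{t+\sqrt2\rho}h(s)\,ds.
\end{equation}

Let $G_j=|\nabla^j(u-Q_\lam)|+|\nabla^{j-1}u_t|$, and fix a small $r$. For $j=1,2$, tameness gives $\|G_j\|_{L^2(\rho\le r)}\le Cr^{3-j}$. For $3\le j\le L$, split the ball at the radii $A\lam$ and $t$. In the first region, use that \eqref{conc} holds in $C^\infty_{\rm loc}$ by Proposition \ref{inner}. In the other two, use \eqref{point}. As $t\to0$, we obtain
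$$\lam^{j-3}\|G_j\|_{L^2(\rho\le r)}\le o(1)+CA^{-j}+Ct^{\nu(j-3)}r^{3\nu}.$$
On $\{\rho\ge r\}$, the functions $\nabla\eta$ and $\eta_1$ tend to $0$ in every $H^k$, by Theorem \ref{T1} and \eqref{Q}. Taking $j\le3$, then $A\to\infty$ and $r\to0$, proves the claim on $\eta$ and $\eta_1$.

Finally, $\|\nabla^j\zeta\|_{L^2}+\|\nabla^{j-1}\zeta_1\|_{L^2}\le2\lam^{j-3}\|G_j\|_{L^2}$. This is bounded for $j=3$ and tends to $0$ for $j=L\ge4$. Interpolation completes the proof. \qed

\section{Smooth solutions with quantized rates}\label{S6}

We prove the first part of Theorem \ref{T3}. Define $\nu>0$ by $\beta(1+\nu)=\ell$.

\subsection{General scheme of the construction}
On the sector $\cC=\{t>0,\ |\rho|\le4t\}$, which contains the light cone, put
$$\lam_0=t^{1+\nu},\qquad r=(\rho^2+\lam_0^2)^{1/2},\qquad X=\lam_0/r,\qquad Y=r/t.$$
Thus $X\le1$, $Y$ is bounded near the vertex, and $XY=t^\nu$. For a weight $m=t^ar^b$, let $S(m)$ be the space of germs at the vertex of smooth even functions on $\cC$ with
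$$|\pa_t^j\pa_\rho^kf|\le C_{jk}\,m\,t^{-j}r^{-k}\quad\text{for all }j,k.$$
Let $S_0^\mu\subset S(t^\mu)$ be defined by the stronger bounds $|\pa^jf|\le C_jt^{\mu-j}$. By evenness, $\rho^{-1}\pa_\rho$ maps $S(m)$ to $S(mr^{-2})$ and $S_0^\mu$ to $S_0^{\mu-2}$. A series whose terms gain unbounded powers of $Y$, or of $t$, has an asymptotic sum. It is obtained in the usual way, by inserting cutoffs $\chi(Y/\ep_i)$, or $\chi(t/\ep_i)$, which are bounded in $S(1)$.

Let $U_0=Q_{\lam_0}$ and $\Phi=(\beta d)^{-1}\lam_0^{-\alpha}(\Lambda Q)(\rho/\lam_0)$. By \eqref{Q},
\begin{equation}\label{Phi}
\begin{gathered}
U_0^{\pm1}\in S(r^{\pm1}),\qquad\Phi^{\pm1}\in S(r^{\mp\alpha}),\qquad t\Phi_t/\Phi\in S(X),\\
(\pa_\rho U_0)^2-1\in S(X),\qquad\pa_tU_0=d\,(t^\ell)'\Phi\in S(XY).
\end{gathered}
\end{equation}
We look for $U=U_0+\Phi w$ with $w\in\cB:=S(t^\ell Y^{1/2})$, and put $E(w)=\Phi^{-1}\cN(U_0+\Phi w)$. Note that
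\begin{equation}\label{small}
\Phi\cB\subset S(rXY^{1/2})\subset S(rt^{\nu/2}).
\end{equation}

Write $\cN=\cN_0+\cT$, where $\cN_0(u)=u_{\rho\rho}+p(1+u_\rho^2)(u_\rho/\rho-1/u)$. By scaling invariance $\cN_0'(U_0)\Phi=0$. Hence
$$\cA:=\Phi^{-1}\circ\cN_0'(U_0)\circ\Phi=\pa_\rho^2+\frac{k(\rho/\lam_0)}\rho\pa_\rho,\qquad k(y)=p+3pQ'^2-\frac{2pyQ'}Q+\frac{2y(\Lambda Q)'}{\Lambda Q}.$$
The function $k$ is smooth and even, $k(0)=p$, and $k-2q-2$ is a symbol of order $-1$. Consequently
\begin{equation}\label{AW}
(\cA-2\pa_t^2-\cW)S_0^\mu\subset S(Xt^{\mu-2}).
\end{equation}
Let $J>0$ solve $yJ'=kJ$. It is comparable to $y^p\langle y\rangle^{2q+2-p}$. In the variables $(t,y=\rho/\lam_0)$, a right inverse of $\cA$ is $\cA^{-1}f=\lam_0^2\int_0^yJ^{-1}\int_0^{y'}Jf$. In these variables the classes $S(m)$ are defined by the fields $t\pa_t$ and $\langle y\rangle\pa_y$, and the integrals commute with $t\pa_t$. Direct integration thus shows that
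\begin{equation}\label{Ainv}
\cA^{-1}S(t^ar^{b-2})\subset S(t^ar^b)\qquad(b>0).
\end{equation}

\begin{lemma}\label{expand}
One has $E(0)+2d(t^\ell)''\in S(Xt^{\ell-2})$. If $w,z\in\cB$ and $z\in S(m)$, then
$$E(w+z)-E(w)-\cA z+2z_{tt}\in S(XY^{1/2}r^{-2}m).$$
\end{lemma}

\begin{proof}
We have
$$(1-u_t^2)\cT(u)=-(1+u_\rho^2)u_{tt}+2u_tu_\rho u_{t\rho}+pu_t^2u_\rho^2(u_\rho/\rho-1/u).$$
Each term on the right contains two $t$ derivatives, and a $t$ derivative falling on $U_0$ gains a factor $X$. So \eqref{Phi} gives the first claim, and also
$$\Phi^{-1}\cT'(U_0)(\Phi z)+2z_{tt}\in S(Xt^{-2}m)=S(XY^2r^{-2}m).$$
For $u\in U_0+\Phi\cB$, the bilinear map $\cN''(u)$ sends $S(m_1)\times S(m_2)$ to $S(m_1m_2r^{-3})$. Taylor's formula and \eqref{small} then put the remaining terms in $S(XY^{1/2}r^{-2}m)$.
\end{proof}

\subsection{The approximate solution}
Since $\ell$ is an integer, $w_1=d(\cE(t^\ell)-t^\ell)$ is a homogeneous polynomial divisible by $\rho^2$. This is the only place where integrality is used. Thus $w_1\in S_0^\ell\cap S(t^\ell Y^2)$, and $\cW w_1=2d(t^\ell)''$. Lemma \ref{expand} and \eqref{AW} give
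$$E(w_1)\in S(Xt^{\ell-2})=S(t^{\ell+\nu}Yr^{-2}).$$

\begin{lemma}\label{step}
Let $\mu\ge\ell+\nu/2$ be a noninteger. Let $w\in\cB$ satisfy $E(w)\in S(t^\mu Y^{1/4}r^{-2})$. Then there is $z\in S(t^\mu)$ with $E(w+z)\in S(t^{\mu+\nu/4}Y^{1/4}r^{-2})$.
\end{lemma}

\begin{proof}
We have $S(t^\mu)\subset\cB$, since $t^\nu\le Y$. If the error $E$ lies in $S(t^\mu Y^cr^{-2})$ with $c>0$, add the correction $-\cA^{-1}E\in S(t^\mu Y^c)$. By Lemma \ref{expand}, the new error lies in $S(t^\mu Y^{c+1/2}r^{-2})$. Iterate, and let $z_1\in S(t^\mu)$ be an asymptotic sum of the corrections. Comparing $z_1$ with the partial sums by Lemma \ref{expand}, we get
$$E(w+z_1)\in\bigcap_cS(t^{\mu-2}Y^c)\subset S_0^{\mu-2}.$$
Lemma \ref{EPD} provides $z_2\in S_0^\mu$ with $\cW z_2=-E(w+z_1)$. By \eqref{AW} and Lemma \ref{expand}, $E(w+z_1+z_2)\in S(XY^{1/2}r^{-2}t^\mu)$. Finally $XY^{1/2}\le t^{\nu/4}Y^{1/4}$.
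\end{proof}

Starting from $w_1$, apply this lemma along an increasing sequence of nonintegers $\mu_i\to\infty$, with $\mu_1\in[\ell+\nu/2,\ell+\nu]$ and $\mu_{i+1}\le\mu_i+\nu/4$. An asymptotic summation gives $U$ with
\begin{equation}\label{U}
U-Q_{\lam_0}\in S(rt^{\nu/2}),\qquad\cN(U)\in\bigcap_NS(t^N).
\end{equation}

\subsection{End of the proof}
The Taylor coefficients of $U$ on the axis, and their derivatives, grow at most like powers of $1/t$. They satisfy \eqref{rec} up to errors which vanish to infinite order at $t=0$. By induction, they differ from those of the formal solution with neck $U(t,0)$ by functions vanishing to infinite order at $t=0$.

Extend these differences by $0$ to $t\le0$. Borel's lemma realizes them as the Taylor coefficients of a smooth even function which vanishes for $t\le0$. Correcting $U$ by this function preserves \eqref{U} and makes $\cN(U)$ flat.

Choose cutoffs $\chi_1,\chi_2$ with $\chi_1=1$ on $[0,7/2]$, $\operatorname{supp}\chi_1\subset[0,4)$, $\chi_2=1$ on $[0,3]$ and $\operatorname{supp}\chi_2\subset[0,7/2)$. Set
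$$\tilde U=\rho+\chi_1(\rho/t)(U-\rho),\qquad f=\chi_2(\rho/t)\cN(U)$$
for $t>0$, and $\tilde U=\rho$, $f=0$ for $t\le0$. By \eqref{Q} and \eqref{U}, Lemma \ref{flat} applies to $\tilde U$ and $f$ in a small triangle centered at the origin. It gives a smooth solution $u$ on $\{\rho\le3t\}$, for small $t>0$, with $u-U$ flat.

By \eqref{U}, $u$ concentrates $Q$, its neck is $t^{\ell/\beta}(1+O(t^{\nu/2}))$, and $e\to0$ along $\rho=2t$. Lemma \ref{remote} with $\kappa=1/2$ extends its restriction to $\{\rho\le2t\}$ to a smooth solution on $(0,T]\times\R^n$. \qed

\section{Quantization of the rate for smooth solutions}\label{S7}

We prove the second part of Theorem \ref{T3}. The neck $\lam$ of the given solution satisfies \eqref{adm}. Extend it as in Section \ref{limit}, and let $u$ be the solution constructed there. Apply uniqueness in the region enclosed by the two characteristics joining a point to the axis. It shows that the given solution equals $u$ on $\{t>\gamma_+(\rho)\}$ near the origin. Hence $u$ is smooth up to $\gamma_+\setminus\{0\}$ from that side.

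\subsection{Choice of the scales}
Let $h=\lam^\beta$ and $\kappa=\liminf_{t\to0}\log h/\log t\ge\beta$. We may assume that $\kappa<\infty$. Fix nonintegers $\kappa_-<\kappa<\kappa_+<\kappa_-+1$. We select scales by a variant of P\'olya's peaks. For $\tau>0$, let $\sigma=\sigma(\tau)$ maximize $h/\omega_\tau$ on $(0,\infty)$, where
$$\omega_\tau(t)=t^{\kappa_-}(t+\tau)^{\kappa_+-\kappa_-}.$$
The maximum exists since $\kappa_-<\kappa$. It tends to infinity as $\tau\to0$ since $\kappa_+>\kappa$. Thus $\sigma\to0$, and for small $\tau$
\begin{equation}\label{peak}
h(\sigma)\ge\sigma^{\kappa_+},\qquad h_\tau(s):=\frac{h(\sigma s)}{h(\sigma)}\le\frac{\omega_\tau(\sigma s)}{\omega_\tau(\sigma)}\le\max_\pm s^{\kappa_\pm}.
\end{equation}
By \eqref{out1}, on $\{|t|\le3\rho\}$,
\begin{equation}\label{m}
|\ba|\le Cm(\rho),\qquad m(\rho):=h(\sigma)\rho^{-\beta}\max_\pm(\rho/\sigma)^{\kappa_\pm}\ge\rho^{\kappa_+-\beta}.
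\end{equation}

\subsection{Key estimate}
Call \emph{arc} a piece of $\pa_-$ characteristic running from the ray $t=3\rho$ to $\gamma_+$. Near the origin, its length in the parameter $\log\rho$ is bounded above and below.

\begin{lemma}\label{inward}
For each $k$ there are $\rho_k$ and $C_k$, independent of $\tau$, such that $|K_k|\le C_km(\rho)$ on the arcs starting at radii at most $\rho_k$.
\end{lemma}

\begin{proof}
By interpolation on the arcs we may assume $k\ge p+\kappa_++2$. On a given arc, let $M_0=\sup|\ba|$ and $M_j=\sup|K_j|$. Then $M_j\le CM_0^{1-j/k}(M_0+M_k)^{j/k}$ for $j\le k$. So the terms of $F_k$ with at least two factors $K_j$ are bounded by $CM_0(M_0+M_k)$. The other terms are handled by Young's inequality. Since $M_0\to0$ at the origin, for any $\ep>0$ we can choose $\rho_k$ so that
$$|F_k|\le\ep M_k+C_\ep M_0,\qquad\Xi_k(\ba)\ge\kappa_++1.$$

Let $M$ be the maximum of $|K_k|/m$ on the union of the arcs starting at radii in $[\rho',\rho_k]$, where $\rho'>0$. From any point of this compact set, follow the $\pa_+$ characteristic in the direction of increasing $\rho$. It stays in the set until it reaches the last arc. There $|K_k|\le Cm$, by smoothness and the lower bound in \eqref{m}. We integrate \eqref{Kk} back from that arc and use $m(s)\le(s/\rho)^{\kappa_+}m(\rho)$ for $s\ge\rho$:
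$$|K_k|\le Cm(\rho)+C(\ep M+C_\ep)\int_\rho^\infty\Big(\frac\rho s\Big)^{\kappa_++1}m(s)\frac{ds}s.$$
The constant in front of $\ep M$ does not depend on $\rho_k$. For small $\ep$ we obtain a bound on $M$ independent of $\rho'$ and $\tau$.
\end{proof}

\subsection{End of the proof}
From any sequence $\tau\to0$, extract a subsequence along which $\tau/\sigma$ converges in $[0,\infty]$ and $h_\tau\to h_*$ weakly-$*$ in $L^\infty$ on bounded sets. Put
$$v_\tau(t,\rho)=\frac{\sigma^\alpha v(\sigma t,\sigma\rho)}{d\,h(\sigma)}.$$
By Lemma \ref{prof} and \eqref{peak},
\begin{equation}\label{blow}
v_\tau-\rho^{-\alpha}\cE h_\tau\to0\quad\text{in }C^1_{\rm loc}(\{\rho>0\}).
\end{equation}
By \eqref{out1}, $v_\tau$ is locally bounded in $C^1$. Hence $v_\tau\to\rho^{-\alpha}\cE h_*$ locally uniformly.

Let $B\ge1$, and take the arc starting at radius $\sigma B/(3+\sqrt2)$. After rescaling by $\sigma$, it converges in $C^1$ to a segment of the line $t+\sqrt2\rho=B$. On this segment the parameter $a=(t-\sqrt2\rho)/B$ covers $[0,1/3]$, and
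$$\cE h_*=c\,(1-a)^{-2q-1}\int_a^1h_*(Bs)(1-s)^q(s-a)^q\,ds.$$
Lemma \ref{inward} and $D_-a_0=a_--a_0$ give $|D_-^k(v_\tau/\rho)|\le C_kB^{\kappa_+-\beta}$ on the rescaled arc, for small $\tau$. So the last integral is $O(B^{\kappa_+})$ in $C^k((0,1/3))$ for every $k$. By Lemma \ref{Liou}, $h_*$ is a polynomial on $(0,\infty)$. In view of \eqref{peak}, either $h_*=0$, or $h_*=cs^\ell$ with $c>0$ and $\ell$ an integer in $(\kappa_-,\kappa_+)$.

We claim that the second case holds, and that
\begin{equation}\label{low}
\liminf h_\tau(s_\tau)>0\quad\text{whenever }s_\tau\to s\in(0,\infty).
\end{equation}
If $n=4$, then \eqref{dal} and \eqref{blow} give $h_\tau(t-\sqrt2\rho)=\pa_-(\rho^3v_\tau)+o(1)$ on the rescaled arcs. The first term on the right is uniformly Lipschitz along them, by Lemma \ref{inward}. So $h_\tau\to h_*$ locally uniformly on $(0,\infty)$. In particular $h_*(1)=1$, and the claim follows. If $n\ge5$, the extra assumption gives $h_*\ge1/C$ on $(1,\infty)$. It also bounds $Ch_\tau(s_\tau)$ from below by the mean of $h_\tau$ on $(0,s/2)$. The claim follows again.

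If $\tau/\sigma$ tended to $0$ or to $\infty$, \eqref{peak} would give $cs^\ell\le s^{\kappa_+}$ for all $s>0$, or $cs^\ell\le s^{\kappa_-}$ for all $s>0$. Both are impossible. So \eqref{low} applies to $s_\tau=\tau/\sigma$, and yields $h(\tau)\ge ch(\sigma)\ge c'\tau^{\kappa_+}$ along the subsequence.

The initial sequence was arbitrary. Hence $\limsup\log h/\log t\le\kappa_+$, and $(\kappa_-,\kappa_+)$ contains an integer. Letting $\kappa_\pm\to\kappa$ completes the proof of Theorem \ref{T3}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first statement follows from Theorem \ref{T3}. For the second, take numbers $s_j\ge1$ and define $\lam$ by
$$\lam(t(s))=\exp(-s),\qquad t(s)=\sum_{j\ge1}2^{-j}(1+s/s_j)^{-1}.$$
All derivatives of $t(s)$ are bounded, and $-t'(s)\ge c(1+s)^{-2}$. So $|\lam^{(k)}|\le C_k\lam|\log\lam|^{C_k}$ near $0$. Thus \eqref{adm} holds, as does \eqref{H} for every $\theta$, and the solution of Theorem \ref{T1} is smooth. The function $\lam$ is increasing and $\lam(2^{-j-1})\le\exp(-s_j)$. It suffices to take $\exp(-s_j)\le\phi(2^{-j-2})$.
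\end{proof}

\appendix
\section{Two results on the Euler--Poisson--Darboux equation}

Fix an integer $N>q+1$.

\begin{lemma}\label{EPD}
If $\mu>2$ is not an integer, then $\cW:S_0^\mu\to S_0^{\mu-2}$ is onto.
\end{lemma}

\begin{proof}
We use the classical operators of Poisson and Sonine,
$$Pf=\int_0^1f(t,s\rho)(1-s^2)^qds,\qquad P'f=\prod_{i=0}^{N-1}(\rho\pa_\rho+2i+1)\int_0^1f(t,s\rho)s^{2q+2}(1-s^2)^{N-q-2}ds.$$
They preserve each class $S_0^\mu$. On smooth even functions, $PP'$ is a positive multiple of the identity and $\cW P=P(\pa_\rho^2-2\pa_t^2)$. Both identities follow from Euler's beta integral for the monomials $\rho^{2k}$, and then by density. It is thus enough to solve $(\pa_\rho^2-2\pa_t^2)g=f$ for $f\in S_0^{\mu-2}$.

We may assume that $f$ is defined on $\cC$ and vanishes for $t\ge1$. The function
$$g_0(t,\rho)=-\int_0^\infty\!\!\int_0^\infty f\big(t+\sqrt2(s+s'),\rho+s-s'\big)\,ds\,ds'$$
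is an even solution on $\cC$, and $|\pa^jg_0|\le C_jt^{\mu-j}$ for $j>\mu$. Since $\cC$ is convex and $\mu\notin\N$, $g_0$ has a Taylor polynomial $\pi$ of degree $\lfloor\mu\rfloor$ at the vertex, and $g=g_0-\pi\in S_0^\mu$. The polynomial $(\pa_\rho^2-2\pa_t^2)\pi$ is $O(t^{\mu-2})$ on $\cC$ and has degree less than $\mu-2$. So it vanishes, and $g$ is the required solution.
\end{proof}

\begin{lemma}\label{Liou}
Let $h$ be measurable on $(0,\infty)$, with $|h(s)|\le C(1+s)^\kappa$ for some $\kappa\ge0$. Assume that for every $k$ the function
$$I_B(a)=\int_a^1h(Bs)(1-s)^q(s-a)^q\,ds$$
is $O(B^\kappa)$ in $C^k((0,1/3))$ as $B\to\infty$. Then $h$ agrees almost everywhere with a polynomial.
\end{lemma}

\begin{proof}
Abel's inversion formula gives, in the sense of distributions on $(0,1)$,
$$h(Bs)(1-s)^q=c\,(-\pa_s)^N\int_s^1I_B(a)(a-s)^{N-q-2}\,da.$$
Split $I_B$ by a cutoff equal to $1$ near $[0,1/4]$ and supported in $[0,1/3)$. In the first piece, differentiate $I_B$. In the second, differentiate the kernel and use $|I_B|\le CB^\kappa$. It follows that $h(B\,\cdot)$ is $O(B^\kappa)$ in $C^k((0,1/4))$. In other words, $|h^{(k)}|\le C_kB^{\kappa-k}$ on $(0,B/4)$. Take $k>\kappa$ and let $B\to\infty$.
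\end{proof}

\end{document}
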